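\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\FF{\mathcal{F}}
\newcommand\KK{\mathcal{K}}
\newcommand\UU{\mathcal{U}}
\newcommand\one{\mathbf{1}}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\title[Dimension reduction for the Riesz transform]{Dimension reduction for the Riesz transform, with an application to area-minimizing hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Riesz transform $T=\nabla(\Delta+V)^{-1/2}$ on Riemannian spaces, possibly singular, that are conic only in the sense of blow-up limits. We assume no lower curvature bound, no uniqueness of tangent cones and no smooth stratification of the singular set. Each cone that arises as a limit of rescalings of the space has an interval of exponents, given by the formulae of H.-Q. Li and Hassell--Lin. We prove that $T$ is bounded on $L^p$ for $p$ in the intersection of these intervals and, under a nondegeneracy condition, for no other $p$.

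The theorem gives the exact range for the Laplacian on every area-minimizing hypersurface in $\RR^{n+1}$, and for the Jacobi operator on every strictly stable one. For the Laplacian the range always contains $(1,15]$. It is $(1,\infty)$ for all such hypersurfaces if and only if Yau's first eigenvalue conjecture holds for the links of area-minimizing cones.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ denote the nonnegative Laplacian. On Euclidean space, the Riesz transform $\nabla\Delta^{-1/2}$ is bounded on $L^p$ for all $1<p<\infty$. The simplest spaces where this can fail are metric cones, and there the answer is known exactly, even with a potential.

Let $(Y,h)$ be a closed connected manifold of dimension $d-1\ge2$. Give $(0,\infty)\times Y$ the metric $dr^2+r^2h$ and the potential $V=V_0/r^2$, where $V_0$ is a smooth real function on $Y$. Suppose that $\Delta_Y+V_0+(d-2)^2/4$ is strictly positive, with eigenvalues $\mu_0^2\le\mu_1^2\le\cdots$, $\mu_j>0$. The numbers $\gamma_j=\mu_j-(d-2)/2$ are the degrees of the homogeneous solutions of $(\Delta+V)u=0$ of locally finite energy.

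\begin{theorem}[Li \cite{Li}, Hassell and Lin \cite{HL}]\label{HL}
Put $\gamma=\gamma_1$ if $V\equiv0$, and $\gamma=\gamma_0$ otherwise. Then $\nabla(\Delta+V)^{-1/2}$ is bounded on $L^p$ exactly for $p$ in the interval
\begin{equation}\label{interval}
\Bigg(\frac{d}{\min(d+\gamma_0,d)},\ \frac{d}{\max(1-\gamma,0)}\Bigg).
\end{equation}
\end{theorem}

In geometry, cones usually appear as limits, and very little may be known about how the limit is approached. An area-minimizing hypersurface is close to a cone at most scales. But the cone may change with the scale, its link may be singular, and the singular set is not known to be a union of manifolds. No asymptotic expansion of the resolvent is available in this situation. The purpose of this paper is to show that the intervals \eqref{interval} still determine the answer.

We work with \emph{conical families}, defined in Section~\ref{sec:families}. Such a family is a compact set of $n$-dimensional spaces with potentials, $n\ge3$, which is closed under rescaling and in which every tangent space is a cone. Its members have Euclidean volume growth, satisfy a Sobolev inequality, and have singular sets of zero capacity. The form of $H=\Delta+V$ is comparable to that of $\Delta$.

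Given a member $X$, let $\KK(X)$ be the set of singular cones that are limits of rescalings of $X$. The centres and the scales may vary arbitrarily. For $K\in\KK(X)$, let $d(K)$ be the codimension in $K$ of its set of vertices. Let $\gamma_0(K)\le\gamma_1(K)$ be the two lowest degrees, counted with multiplicity, of homogeneous solutions on $K$. Put $\gamma(K)=\gamma_1(K)$ if $V\equiv0$ on $X$, and $\gamma(K)=\gamma_0(K)$ otherwise. These numbers define an interval $I(K)$ by \eqref{interval}. We call $X$ \emph{nondegenerate} in either of the following cases:
\begin{enumerate}
\item[(a)] $V\equiv0$, and each $K\in\KK(X)$ has connected regular part;
\item[(b)] $V\not\equiv0$, and for each $K\in\KK(X)$ the potential of $K$ does not vanish identically on any component of the regular part.
\end{enumerate}
Here is the main result. Throughout, $1<p<\infty$.

\begin{theorem}\label{main}
Let $X$ belong to a conical family. Then $T=\nabla H^{-1/2}$ is bounded on $L^p(X)$ for all $p$ in the open interval
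\begin{equation}\label{IX}
I(X)=\bigcap_{K\in\KK(X)}I(K),
\end{equation}
where an empty intersection means $(1,\infty)$. If $X$ is nondegenerate, then $T$ is bounded on $L^p(X)$ if and only if $p\in I(X)$.
\end{theorem}

\begin{remark}
When $X$ is a cone with smooth link, this is Theorem~\ref{HL}, which we do not use. Theorem~\ref{main} also covers asymptotically conic manifolds; see Section~\ref{sec:examples}.
\end{remark}

By an \emph{area-minimizing hypersurface} we mean the boundary of a set of least perimeter in $\RR^{n+1}$. It may be singular. Let $A$ be its second fundamental form. Each $K\in\KK(X)$ is then a product $\RR^{n-d}\times C$, where $d=d(K)\ge7$ and $C\subset\RR^{d+1}$ is an area-minimizing cone. Let $\Sigma$ be the regular part of the link of $C$. On $C$, the function $c|A|^2$ is an inverse square potential, and $I(K)$ is computed from $\Delta_\Sigma+c|A_\Sigma|^2$ exactly as in Theorem~\ref{HL}.

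\begin{theorem}\label{minimal}
Let $X\subset\RR^{n+1}$ be an area-minimizing hypersurface.
\begin{enumerate}
\item[\rm(i)] For every $c>-1$, including $c=0$, the operator $\nabla(\Delta+c|A|^2)^{-1/2}$ is bounded on $L^p(X)$ if and only if $p$ lies in the interval \eqref{IX}.
\item[\rm(ii)] The same holds for the Jacobi operator, $c=-1$, if $X$ is strictly stable in the sense that $\int|A|^2f^2\le(1-\varepsilon)\int|\nabla f|^2$ for some $\varepsilon>0$ and all test functions $f$ on the regular part.
\item[\rm(iii)] The operator $\nabla\Delta^{-1/2}$ is bounded on $L^p(X)$, with a bound depending only on $n$ and $p$, for
\[
1<p<\tfrac76\big(7+\sqrt{37}\big)=15.26\ldots.
\]
\end{enumerate}
\end{theorem}

The hypothesis in (ii) cannot be dropped, since it is equivalent to boundedness on $L^2$. We do not claim that the number in (iii) is optimal. Yau \cite{Y} conjectured that the first positive eigenvalue of a closed embedded minimal hypersurface of the unit sphere equals its dimension. Whether all exponents are allowed in (iii) is a case of this conjecture, with singular links admitted, and we leave it open.

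\begin{corollary}\label{yau}
The following statements are equivalent.
\begin{enumerate}
\item[\rm(i)] On every area-minimizing hypersurface in $\RR^{n+1}$, the operator $\nabla\Delta^{-1/2}$ is bounded on $L^p$ for all $1<p<\infty$.
\item[\rm(ii)] The link of every area-minimizing cone in $\RR^{n+1}$ has first positive eigenvalue $n-1$.
\end{enumerate}
\end{corollary}

\begin{remark}
Yau's conjecture is known for isoparametric hypersurfaces \cite{TY}; see \cite{Ch} for constant scalar curvature. So $\nabla\Delta^{-1/2}$ is bounded on $L^p(X)$ for all $1<p<\infty$ whenever the links $\Sigma$ that occur for $X$ are isoparametric.
\end{remark}

\subsection{Strategy of the proof}
Suppose that a unit ball of $X$ is close to a cone $K$. Its vertices can be covered by about $\tau^{d-n}$ balls of radius $\tau$. On each of them, the gradient of a solution is larger than on the unit ball by a factor of at most about $\tau^{\gamma-1}$, if $\gamma\le 1$. Passing to the small balls therefore multiplies a discrete $p$-energy by $\tau^{d-p(1-\gamma)}$. This is a gain exactly when $p$ is below the upper endpoint of \eqref{interval}.

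In Section~\ref{sec:resolvent} we show that, uniformly at all points, only a small proportion of scales are far from conical. The gain can then be iterated. The result is an $L^p$ estimate for solutions, and then for the resolvent, which decays like a power of the regularity scale.

In Section~\ref{sec:riesz} we split $T$ at the regularity scale. The part near the diagonal is a Calder\'on--Zygmund operator, and the power decay lets us sum the rest. For the converse, we pass a resolvent estimate to an extremal cone and test it on a homogeneous solution.

\subsection{Relation to previous work}
For $p\le2$, the operator $\nabla\Delta^{-1/2}$ is bounded on every complete manifold. This was recently proved by Chen, Jiang, Li and Li \cite{CJLL}, after earlier work of Coulhon and Duong \cite{CD}. For $p>2$, boundedness holds under nonnegative Ricci curvature \cite{Ba}. General criteria in terms of the heat semigroup or of harmonic functions are given in \cite{ACDH,Sh,CJKS,CDLY}.

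Exact ranges were found for cones in \cite{Li,HL}, for Euclidean ends by Carron, Coulhon and Hassell \cite{CCH}, and for asymptotically conic manifolds by Guillarmou and Hassell \cite{GH}. Carron \cite{Ca} treats quadratic decay of the Ricci curvature, and He \cite{He} treats an integrability condition on its negative part. Both localize at a scale set by the curvature, as we do. Akutagawa, Carron and Mazzeo \cite{ACM} obtain H\"older exponents on smoothly stratified spaces from the spectra of the links.

Area-minimizing hypersurfaces need not be asymptotically conic in the sense of \cite{GH}. For example, the tangent cones at infinity of a nonaffine entire minimal graph are singular along a line. As far as we know, the best general result for smooth minimizers was boundedness for $p<2+\varepsilon$. It follows from the Poincar\'e inequality of Bombieri and Giusti \cite{BG} and a theorem of Auscher and Coulhon \cite{AC}.

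Several ideas in the proof come from elsewhere. Dimension reduction is due to Federer \cite{Fe}. Cone splitting, and the sorting of points by their sets of nonconical scales, are taken from the quantitative stratification of Cheeger and Naber \cite{CN}. We use them with weights given by a solution, and without a monotonicity formula. Simon \cite{Si3} iterated growth rates on cones to estimate positive supersolutions on minimal submanifolds. Such rates are played against the dimension of the singular set in \cite{CMS}. The use of approximation by model solutions to prove $W^{1,p}$ estimates goes back to \cite{CP}. Our argument for $p<2$ follows Sikora \cite{Sik} and Blunck and Kunstmann \cite{BK}. Proposition~\ref{CW} is the argument of Choi and Wang \cite{CW}, with a cutoff near the singular set.

\section{Conical families}\label{sec:families}

\subsection{Spaces}
Fix $N\ge n\ge3$ and $\Lambda\ge1$. A \emph{space} consists of a closed set $X\subset\RR^N$ containing $0$, an open dense subset $X^\circ\subset X$ that is a smooth $n$-dimensional submanifold, and a smooth Riemannian metric $g$ and smooth real function $V$ on $X^\circ$. We require $X^\circ$ to be maximal: it contains every point near which $X$ is a smooth submanifold to which $g$ and $V$ extend smoothly. The metric $g$ need not be the induced one.

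We write $B(x,r)$ for the part of $X$ in the open Euclidean ball with centre $x\in X$. Gradients, integrals and the measure $|\cdot|$ refer to $g$, and $X\setminus X^\circ$ has measure zero. Functions are real valued. We always assume the following, where $f\in C_c^\infty(X^\circ)$ and $v$ is a tangent vector.
\begin{enumerate}
\item[(H1)] $|v|\le|v|_g\le\Lambda|v|$, and $\Lambda^{-1}r^n\le|B(x,r)|\le\Lambda r^n$ for all $x\in X$, $r>0$.
\item[(H2)] $\|f\|_{n/(n-1)}\le\Lambda\|\nabla f\|_1$.
\item[(H3)] $\int|V|f^2\le\Lambda\|\nabla f\|_2^2$ and $\|\nabla f\|_2^2\le\Lambda Q(f)$, where $Q(f)=\int(|\nabla f|^2+Vf^2)$.
\item[(H4)] $C_c^\infty(X^\circ)$ is dense in $W^{1,2}=W^{1,2}(X^\circ)$.
\end{enumerate}
Given (H1), the usual cutoff argument shows that (H4) holds if $\mathcal H^{n-2}(X\setminus X^\circ)=0$.

Let $H$ be the self-adjoint operator of the form $Q$ on $W^{1,2}$. By (H4), its domain consists of those $u\in W^{1,2}$ for which $(\Delta+V)u$, computed on $X^\circ$, lies in $L^2$. By (H2),
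\begin{equation}\label{sob}
\|f\|_{2n/(n-2)}\lesssim\|\nabla f\|_2,\qquad f\in W^{1,2}.
\end{equation}
Hence $H$ is injective, and $T=\nabla H^{-1/2}$ is bounded on $L^2$ by (H3).

For bounded Lipschitz $\varphi$ we have $Q(e^\varphi f,e^{-\varphi}f)=Q(f)-\int|\nabla\varphi|^2f^2$. This gives the Davies--Gaffney estimate, which is equivalent to finite propagation speed \cite{Sik}. We use it in the following form. If $F$ is an even Schwartz function with $\operatorname{supp}\widehat F\subset[-1,1]$, then $F(t\sqrt H)$ enlarges supports by a Euclidean distance of at most $t$. By approximation, the same holds for even, bounded, continuous $F$ with this Fourier support.

A \emph{solution} in an open set $B\subset X$ is a smooth solution of $(\Delta+V)u=0$ on $B\cap X^\circ$ such that $u$ and $\nabla u$ are square integrable on compact subsets of $B$. By (H4), the equation may be tested against $W^{1,2}$ functions with compact support in $B$. So for a cutoff function $\eta$,
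\begin{equation}\label{cacc}
\|\nabla(\eta u)\|_2^2\le\Lambda Q(\eta u)=\Lambda\int|\nabla\eta|^2u^2 .
\end{equation}

\subsection{Convergence}
The \emph{rescaling} $X_{x,r}$ is the set $(X-x)/r$, with the metric $r^{-2}g$ and the potential $r^2V$ carried over to it. It satisfies (H1)--(H4) with the same constant.

We write $X_i\to X$ if the sets converge locally in Hausdorff distance, and the convergence is smooth near $X^\circ$. The latter means that near each compact subset of $X^\circ$, for large $i$, the set $X_i$ consists of regular points and is a single normal graph over $X^\circ$, and that the graphs, metrics and potentials converge in $C^\infty$. In this case, for every $R$,
\begin{equation}\label{noloss}
\lim_{\delta\to0}\limsup_{i\to\infty}\big|\{z\in X_i:\ |z|<R,\ \dist(z,X\setminus X^\circ)<\delta\}\big|=0 .
\end{equation}
Indeed, take a maximal $\delta$-separated subset of $B(0,R+1)\setminus X^\circ$. By (H1), the measure in \eqref{noloss} is at most a constant times the measure in $X$ of the $\delta$-neighbourhood of $B(0,R+1)\setminus X^\circ$, which tends to zero.

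By maximality of $X^\circ$, a space is determined by the image of its measure under $z\mapsto(z,g_z,\arctan V(z))$, where $g_z$ is viewed as an $N\times N$ matrix. By \eqref{noloss}, these measures converge vaguely when the spaces converge. Hence limits are unique, and on a sequentially compact set of spaces convergence is given by a metric.

A point $x$ is a \emph{vertex} of $X$ if $X_{x,r}$ does not depend on $r$ and the one-form $g(\xi,\cdot)$ is closed, where $\xi(z)=z-x$. The second condition is automatic for the induced metric. A \emph{cone} is a space $K$ with a vertex at $0$. If $0\in K^\circ$, then $K$ is a linear subspace with constant metric and $V=0$, and we call it \emph{flat}. Otherwise we call it \emph{singular}. Limits of cones are cones, and limits of singular cones are singular.

\begin{definition}
A \emph{conical family} is a set $\FF$ of spaces, with common $n,N,\Lambda$, such that
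\begin{enumerate}
\item[(i)] all rescalings of members of $\FF$ belong to $\FF$;
\item[(ii)] every sequence in $\FF$ has a subsequence converging to a member of $\FF$;
\item[(iii)] if $X\in\FF$, $r_i\to0$ and $X_{0,r_i}\to K$, then $K$ is a cone.
\end{enumerate}
\end{definition}

For $X\in\FF$, the closure $\FF(X)$ of the set of rescalings of $X$ is again a conical family. The set $\KK(X)$ in Theorem~\ref{main} consists of its singular cones.

\begin{lemma}\label{compact}
Let $X_i\to X$, and let $u_i$ be solutions in $B(0,2)\subset X_i$ with $L^2$ norm at most $1$. Then a subsequence converges, smoothly on the regular part, to a solution $u$ in $B(0,2)\subset X$. The measures with densities $u_i$ and $u_i^2$ converge vaguely in the ball to those with densities $u$ and $u^2$.
\end{lemma}

\begin{proof}
Interior elliptic estimates give smooth convergence on the regular part. By \eqref{cacc} and Fatou's lemma, $\nabla u$ is locally in $L^2$. By \eqref{sob} and \eqref{cacc}, the $u_i$ are bounded in $L^{2n/(n-2)}$ on smaller balls. H\"older's inequality and \eqref{noloss} then show that no $L^2$ mass is lost near the singular set.
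\end{proof}

\subsection{Examples}\label{sec:examples}

\emph{Area-minimizing hypersurfaces.} We use the following classical facts; see \cite{Si1}. These hypersurfaces satisfy (H1) for the induced metric, with a dimensional constant. Their singular sets have dimension at most $n-7$, and are empty if $n\le6$. Those through $0$ form a compact set under local Hausdorff convergence, and convergence is smooth and single-sheeted near regular points of the limit. Their blow-ups are cones. They satisfy (H2) by the Michael--Simon inequality \cite{MS}, and they are stable:
\[
\int|A|^2f^2\le\int|\nabla f|^2,\qquad f\in C_c^\infty(X^\circ).
\]
So for each $c>-1$, those through $0$ form a conical family with $V=c|A|^2$. For $c=-1$ the same is true of the strictly stable ones with a fixed $\varepsilon$, because that condition is preserved by rescaling and by limits.

\emph{Cones and asymptotically conic manifolds.} Embed the cross section $Y$ in a sphere about $0$, not as a great sphere. Embed the cone, or the end of the manifold, in the Euclidean cone over $Y$. After a dilation, (H1) holds, and (H2) is the standard isoperimetric inequality for these spaces. Let $V$ be asymptotic, with all derivatives, to $V_0/r^2$, and assume (H3). In the setting of Theorem~\ref{HL}, (H3) follows from Hardy's inequality. A limit of rescalings is either a rescaling, a translate of the cone over $Y$, or a flat cone. These spaces form a conical family with exactly one singular cone.

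\emph{Potentials from harmonic maps.} Take $X=\RR^n$ and $V=c|\nabla\varphi|^2$, where $\varphi:\RR^n\to S^k$ is locally energy minimizing, $k\ge3$, and $0\ne c>-(k-2)/k$. The stability inequality $\frac{k-2}{k}\int|\nabla\varphi|^2f^2\le\int|\nabla f|^2$ of \cite{SU} gives (H3) and uniform energy bounds. The compactness, partial regularity and monotonicity theorems \cite{Si2} show that these spaces form a conical family.

\section{The limit cones}

Let $K$ be a singular cone, and put $\rho=|\xi|_g$, so that $|z|\le\rho\le\Lambda|z|$. Since $\mathcal L_\xi g=2g$ and $g(\xi,\cdot)$ is closed, $\nabla\xi$ is the identity. Therefore
\[
K^\circ=(0,\infty)\times Z,\qquad g=d\rho^2+\rho^2h,\qquad V=V_0/\rho^2,
\]
where $Z=K^\circ\cap\{\rho=1\}$ has finite volume but may be incomplete.

Apply (H3) to $\chi(\rho)\phi$, with $\phi\in W^{1,2}(Z)$ and $\chi\in C_c^\infty(0,\infty)$ nearly optimal in Hardy's inequality. It follows that the form of $\Delta_Z+V_0+(n-2)^2/4$ is comparable to $\|\phi\|^2_{W^{1,2}(Z)}$. By \eqref{sob}, $W^{1,2}(Z)$ embeds in $L^{2n/(n-2)}(Z)$, and hence compactly in $L^2(Z)$. So this form has an orthonormal basis of eigenfunctions $\phi_j$, with eigenvalues $\mu_j^2$, $0<\mu_0\le\mu_1\le\cdots$. We define
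\[
\gamma_j=\gamma_j(K)=\mu_j-\frac{n-2}2,\qquad w_j=\rho^{\gamma_j}\phi_j .
\]
Each $w_j$ is a solution on $K$. If $V\equiv0$, then $\gamma_0=0$ and we take $\phi_0$ constant.

\begin{lemma}\label{decay}
Let $u$ be a solution near $\{\rho\le R\}$. For $t<R$,
\[
t^{-n}\int_{\rho<t}u^2\le\Big(\frac tR\Big)^{2\gamma_0}R^{-n}\int_{\rho<R}u^2 .
\]
If $V\equiv0$ and $u$ has mean zero on $\{\rho<R\}$, then $\gamma_0$ may be replaced by $\gamma_1$.
\end{lemma}

\begin{proof}
Test the equation with $\chi(\rho)\phi_j$. The coefficient $\int_Zu\phi_j$ then solves an Euler equation, so it equals $a_j\rho^{\gamma_j}+b_j\rho^{2-n-\gamma_j}$. Since $\partial_\rho u$ is square integrable near $0$, we have $b_j=0$. Thus $u=\sum a_jw_j$, with $a_0=0$ in the second case. The claim follows by orthogonality.
\end{proof}

In particular, $\gamma_0$ is the least degree of a nonzero homogeneous solution. If $V\equiv0$, then $\gamma_1$ is the least degree of a nonconstant one.

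\begin{lemma}\label{spine}
The vertices of $K$ form a linear subspace $S$, and $d=d(K)=n-\dim S\ge1$. Translations along $S$ preserve $(K,g,V)$. Suppose that $j=0$, or that $j=1$, $V\equiv0$ and $\gamma_1<1$. Then:
\begin{enumerate}
\item[\rm(i)] $w_j$ is invariant under these translations;
\item[\rm(ii)] if $m\in\{0,1\}$, $\nabla^mw_j\not\equiv0$ and $d+p(\gamma_j-m)\le0$, then $\nabla^mw_j$ is not in $L^p$ near $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e\in S$. Composing dilations about $0$ and about $e$ gives all translations along $\RR e$. They preserve the space, and hence its set of vertices, so $S$ is a subspace. No vertex is regular. At a regular point $z$, both $S$ and the vector $z\notin S$ are tangent to $K$, so $d\ge1$.

The function $v=w_j(\cdot+e)-w_j$ is a solution. Integrating $\nabla w_j$ along segments parallel to $e$ gives $R^{-n}\int_{\rho<R}v^2\lesssim R^{2\gamma_j-2}$ for large $R$. In both cases $\gamma_j-1<\gamma_0$. Letting $R\to\infty$ in Lemma~\ref{decay} gives $v=0$.

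For (ii), choose a nonempty bounded open set $D\subset K^\circ$ on which $|\nabla^mw_j|$ has a positive lower bound and $a<\dist(\cdot,S)<2a$ for some $a>0$. Consider the sets $2^{-l}(D+e)$, where $l\ge0$ and $e$ runs over the points of a coarse lattice in $S$ with $|e|\le2^l$. They are disjoint and lie in a bounded set. The integral of $|\nabla^mw_j|^p$ over their union is at least a constant times
\[
\sum_l2^{l(n-d)}2^{-l(n+p(\gamma_j-m))}=\infty .
\]
By homogeneity, the integral diverges on every neighbourhood of $0$.
\end{proof}

By (i) and the description of $\gamma_0,\gamma_1$ as least degrees,
\begin{equation}\label{product}
K\text{ and }K\times\RR\text{ have the same }d\text{ and }\gamma_0,\text{ and, if }V\equiv0,\text{ the same }\min(\gamma_1,1).
\end{equation}

From now on, fix a conical family $\FF$. We call it \emph{free} if $V\equiv0$ on all its members. Put $\gamma(K)=\gamma_1(K)$ if $\FF$ is free, and $\gamma(K)=\gamma_0(K)$ otherwise. Define
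\begin{equation}\label{exponents}
\frac1{p_+}=\sup_K\frac{\max(1-\gamma(K),0)}{d(K)},\qquad
\frac1{q_+}=1-\frac1{p_-}=\sup_K\frac{\max(-\gamma_0(K),0)}{d(K)}.
\end{equation}
The suprema are over the singular cones in $\FF$, and are zero if there are none.

\begin{lemma}\label{attained}
Each supremum in \eqref{exponents} is attained if it is positive. Hence $I(X)=(p_-,p_+)$ when $\FF=\FF(X)$.
\end{lemma}

\begin{proof}
Let $j\in\{0,1\}$ be the index involved. Take a maximizing sequence $K_i\to K$ with $d(K_i)=d$ and $\gamma_j(K_i)\to\bar\gamma$. Then $K$ is a singular cone. Limits of vertices are vertices, so $d(K)\le d$.

Normalize the solutions $w_j$ on $K_i$ in $L^2(B(0,2))$. By homogeneity, their norms on $B(0,1)$ are bounded below. Lemma~\ref{compact} gives a nonzero homogeneous solution of degree $\bar\gamma$ on $K$. If $j=1$, it has mean zero on $\{\rho<1\}$, so it is nonconstant. Hence $\gamma_j(K)\le\bar\gamma$.
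\end{proof}

\section{Resolvent estimates}\label{sec:resolvent}

Constants below may depend on $\FF$ and on the exponents, but not on $X\in\FF$.

\subsection{The regularity scale}
Call $B(x,r)$ \emph{regular} if it lies in $X^\circ$, it is the part of the graph of a smooth $1$-Lipschitz map $P\to P^\perp$ inside the Euclidean ball, for some $n$-plane $P$, and in the coordinates given by projection to $P$ we have
\[
r^l|\partial^lg|\le1\quad(1\le l\le2n),\qquad r^{l+2}|\partial^lV|\le1\quad(0\le l\le2n).
\]
Let $s(x)$ be the supremum of such $r$, and put $s=0$ off $X^\circ$. If $B(x,r)$ is regular, so is $B(y,r')$ whenever $|x-y|+r'\le r$. Thus $s$ is either $1$-Lipschitz or identically infinite. It is positive on $X^\circ$ and scales like a length. It also has the following two properties.
\begin{enumerate}
\item[(S1)] If $X_i$ converges to a flat cone and the points $y_i\in X_i$ are bounded, then $s(y_i)\to\infty$.
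\item[(S2)] If $r<s(x)$ and $u$ is a solution in $B(x,r)$, then
\[
|u(x)|+r|\nabla u(x)|\lesssim r^{-n/2}\|u\|_{L^2(B(x,r))}.
\]
\end{enumerate}
The first follows from smooth convergence. The second is a case of the interior elliptic estimate
\begin{equation}\label{interior}
\sum_{i\le2}r^i|\nabla^iv(x)|\lesssim r^{-n/2}\sum_{l\le n}r^{2l}\|(\Delta+V)^lv\|_{L^2(B(x,r))},\qquad r<s(x).
\end{equation}

\subsection{Conical scales}

\begin{lemma}\label{most}
Let $\UU\subset\FF$ be an open set containing all the cones, and let $\tau,\eta\in(0,1)$. There is a number $J_1$ such that, for all $X\in\FF$, $y\in X$ and $J\ge0$,
\[
\#\{0\le j<J:\ X_{y,\tau^j}\notin\UU\}\le\eta J+J_1 .
\]
\end{lemma}

\begin{proof}
We use a block argument familiar from ergodic theory. The map $R(X)=X_{0,\tau}$ is continuous on $\FF$. Every limit point of $R^jX$ is a cone, so $R^jX\in\UU$ for large $j$. Hence there is $L(X)\ge1$ such that at most $\eta L(X)$ of the spaces $R^jX$, $0\le j<L(X)$, lie outside $\UU$. The same number works in a neighbourhood of $X$. By compactness we may choose $L\le J_1$ on all of $\FF$.

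Now cut the orbit of $X_{y,1}$ into consecutive blocks, where the block starting at $X'$ has length $L(X')$. The first $J$ terms consist of complete blocks and at most $J_1$ further terms.
\end{proof}

Fix $m\in\{0,1\}$ and $p\ge2$. Put $\beta(K)=\min(\gamma_0(K),0)$ if $m=0$, and $\beta(K)=\min(\gamma(K)-1,0)$ if $m=1$. Then $-n\le\beta(K)\le0$. Suppose that, for some $\kappa>0$,
\begin{equation}\label{kappa}
d(K)+p\beta(K)\ge\kappa\qquad\text{for every singular cone }K\in\FF .
\end{equation}
For a solution $u$, define
\[
E_u(x,r)=r^{-m-n/2}\inf_c\|u-c\|_{L^2(B(x,r))}.
\]
Here $c$ ranges over $\RR$ if $m=1$ and $\FF$ is free, and $c=0$ otherwise.

\begin{lemma}\label{step}
There is a constant $C_0$ such that, for each $0<\tau<1/(6\Lambda)$, some open set $\UU\subset\FF$ containing all the cones has the following property. Let $u$ be a solution in $B(x,2r)\subset X$. Let $\{y_i\}\subset B(x,r)$ be $\tau r$-separated, with $X_{y_i,r}\in\UU$ and $s(y_i)\le r$. Then
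\[
\sum_i\tau^nE_u(y_i,2\tau r)^p\le C_0\tau^\kappa E_u(x,2r)^p .
\]
\end{lemma}

\begin{proof}
Fix $\tau$. Suppose that the inequality fails for the $1/l$-neighbourhood of the set of cones, for every $l$. After rescaling we have counterexamples $X_l,u_l,\{y_i^l\}$ with $x=0$ and $r=1$. Subtract the optimal $c$ and normalize, so that $\|u_l\|_{L^2(B(0,2))}=1$ and $E_{u_l}(0,2)=2^{-m-n/2}$.

The number of points is between $1$ and $C\tau^{-n}$. Pass to a subsequence along which this number is constant, $X_l\to X$, $y_i^l\to y_i$, and $u_l\to u$ as in Lemma~\ref{compact}. Each $y_i$ is a vertex of $X$. So $X$ is a translate of a cone $K\in\FF$, which is singular by (S1). By Lemma~\ref{spine}, the $y_i$ lie in an affine subspace of dimension $n-d(K)$. Hence there are at most $C\tau^{d(K)-n}$ of them.

Apply Lemma~\ref{decay} at the vertex $y_i$, with $t=3\Lambda\tau$ and $R=1/2$. It gives $E_u(y_i,3\tau)\le C\tau^{\beta(K)}$. Therefore
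\[
\limsup_l\sum_i\tau^nE_{u_l}(y_i^l,2\tau)^p\le C\sum_i\tau^nE_u(y_i,3\tau)^p\le C_1\tau^{d(K)+p\beta(K)}\le C_1\tau^\kappa,
\]
where $C_1$ depends only on $n,\Lambda,p$. This is a contradiction if $C_0>2^{p(m+n/2)}C_1$.
\end{proof}

\subsection{An estimate for solutions}

\begin{proposition}\label{solutions}
Assume \eqref{kappa}. For every solution $u$ in $B(x_0,2)$ and every $0<\sigma\le\infty$,
\[
\int_{B(x_0,1)\cap\{s\le\sigma\}}|\nabla^mu|^p\lesssim\min(\sigma,1)^{\kappa/2}\,\|u\|^p_{L^2(B(x_0,2))}.
\]
\end{proposition}

\begin{proof}
Put $a=p(1+n/2)$. For $\tau\le1/2$, a $\tau r$-separated set $\{y_i\}\subset B(x,r)$ has at most $C\tau^{-n}$ points, and $B(y_i,2\tau r)\subset B(x,2r)$. After enlarging $C_0$, every such set therefore satisfies
\begin{equation}\label{trivial}
\sum_i\tau^nE_u(y_i,2\tau r)^p\le C_0\tau^{-a}E_u(x,2r)^p .
\end{equation}
Choose $\tau<1/(6\Lambda)$ with $2C_0\le\tau^{-\kappa/4}$. Then take $\UU$ from Lemma~\ref{step}. Finally, put $\eta=\kappa/(4\kappa+4a)$ and take $J_1$ from Lemma~\ref{most}.

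Fix $J\ge1$. For $\omega\subset\{0,\dots,J-1\}$, let $G_\omega$ be the set of $y\in B(x_0,1)$ such that
\[
s(y)\le\tau^J\quad\text{and}\quad\{0\le j<J:\ X_{y,\tau^j}\notin\UU\}=\omega .
\]
If $G_\omega$ is nonempty, then $\#\omega\le\eta J+J_1$.

For each such $\omega$, build a tree of points with root $x_0$. The children of a point $x$ of generation $j<J$ are the points of a maximal $\tau^{j+1}$-separated subset of $G_\omega\cap B(x,\tau^j)$. By induction, the balls $B(x,\tau^j)$ of generation $j$ cover $G_\omega$, and their doubles lie in $B(x_0,2)$. Put
\[
W_j^\omega=\sum_{x\text{ of generation }j}\tau^{jn}E_u(x,2\tau^j)^p .
\]
If $j\notin\omega$, Lemma~\ref{step} gives $W_{j+1}^\omega\le C_0\tau^\kappa W_j^\omega$. If $j\in\omega$, then \eqref{trivial} gives $W_{j+1}^\omega\le C_0\tau^{-a}W_j^\omega$. There are at most $2^J$ sets $\omega$, so
\[
\sum_\omega W_J^\omega\le(2C_0)^J\tau^{\kappa J-(\kappa+a)(\eta J+J_1)}E_u(x_0,2)^p\lesssim\tau^{\kappa J/2}E_u(x_0,2)^p .
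\]

Let $z\in B(x_0,1)$ satisfy $\tau^{J+1}<s(z)\le\tau^J$. Then $z\in B(x,\tau^J)$ for some $x$ of generation $J$ in one of the trees. By (S2) in $B(z,\tau^{J+1})$, applied to $u-c$, we have $|\nabla^mu(z)|\lesssim E_u(x,2\tau^J)$. Hence
\[
\int_{B(x_0,1)\cap\{\tau^{J+1}<s\le\tau^J\}}|\nabla^mu|^p\lesssim\tau^{\kappa J/2}E_u(x_0,2)^p .
\]
Sum over the $J$ with $\tau^{J+1}<\sigma$. On $\{s>\tau\}$, use (S2) directly. The set $\{s=0\}$ has measure zero.
\end{proof}

\subsection{Functions of $H$}
Put $M=n+2$. The next estimate applies in particular to $(1+t^2H)^{-M}$.

\begin{proposition}\label{resolvent}
Let $m=0$ and $2\le p<q_+$, or let $m=1$ and $2\le p<p_+$. There is $\delta>0$ such that, whenever $|F(\lambda)|\le(1+\lambda)^{-M}$ on $[0,\infty)$, $t>0$ and $0<\sigma\le\infty$,
\[
\big\|\one_{\{s\le\sigma\}}\nabla^mF(t\sqrt H)f\big\|_p\lesssim t^{n/p-n/2-m}\min(\sigma/t,1)^\delta\,\|f\|_2 .
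\]
\end{proposition}

\begin{proof}
Condition \eqref{kappa} holds with $\kappa=1-p/q_+$ or $\kappa=1-p/p_+$ respectively. Put $\delta=\kappa/(2p)$.

The products $X\times\RR$, $X\in\FF$, form a conical family of dimension $n+1$. Here (H4) follows from the density of tensor products, and (H2) follows from
\[
\iint|f|^{\frac{n+1}n}\le\Big\|\sup_t|f(\cdot,t)|\Big\|_1^{1/n}\int\|f(\cdot,t)\|_{\frac n{n-1}}\,dt\lesssim\|\nabla f\|_1^{\frac{n+1}n}.
\]
The other conditions are immediate. By \eqref{product}, condition \eqref{kappa} holds for the products. The proof of Proposition~\ref{solutions} used only the scaling of $s$, its positivity on the regular part, (S1) and (S2). It therefore applies on $X\times\RR$ with $s(x,t):=s(x)$.

The function $e^{-t\sqrt H}f(x)$ is a solution on $X\times(0,\infty)$. Cover $X\times[2,3]$ by unit balls centred at $(x_i,5/2)$, where $\{x_i\}$ is maximal $\frac12$-separated. Their doubles have bounded overlap. Apply Proposition~\ref{solutions} and sum, using $\ell^2\subset\ell^p$. After H\"older's inequality in $t$ and a rescaling, we obtain for every $r>0$
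\[
\int_{2r}^{3r}\big\|\one_{\{s\le\sigma\}}\nabla^me^{-t\sqrt H}f\big\|_p\frac{dt}t\lesssim r^{n/p-n/2-m}\min(\sigma/r,1)^\delta\,\|f\|_2 .
\]
Insert this in
\[
(1+\sqrt H)^{-M}=\frac1{\Gamma(M)}\int_0^\infty t^Me^{-t}e^{-t\sqrt H}\,\frac{dt}t
\]
and sum over $r=(3/2)^j$, $j\in\mathbb Z$. The sum converges because $M>n/2+1+\delta$. This proves the claim for $t=1$ and $F(\lambda)=(1+\lambda)^{-M}$. The general case follows by the spectral theorem and rescaling.
\end{proof}

\section{The boundedness of the Riesz transform}\label{sec:riesz}

\subsection{A formula for $T$}
Choose a real even Schwartz function $\theta$, vanishing to order $2n$ at $0$, with $\operatorname{supp}\widehat\theta\subset[-\frac12,\frac12]$ and $\int_0^\infty\theta^2=1$. Put $\psi=\theta^2$ and $\Phi(\lambda)=\int_{|\lambda|}^\infty\psi$. For $0<a<b<\infty$, let
\[
T_{a,b}=\int_a^b\nabla\psi(t\sqrt H)\,dt=T\big(\Phi(a\sqrt H)-\Phi(b\sqrt H)\big),
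\]
and let $T_{a,b}=0$ if $a\ge b$. These operators are uniformly bounded on $L^2$, and converge strongly to $T$ as $a\to0$ and $b\to\infty$. So it suffices to bound them uniformly on $L^p$.

For $k\in\mathbb Z$, put $D_k=\{2^k<s\le2^{k+1}\}$ and $t_k=2^k/8$. If $s\equiv\infty$, use instead a single set $D_k=X$ with $t_k>b$. Then $T_{a,b}=T_1+T_2$, where
\[
T_1=\sum_k\one_{D_k}T_{a,\min(b,t_k)},\qquad T_2=\sum_k\one_{D_k}T_{\max(a,t_k),b}.
\]

\subsection{The diagonal region}

\begin{proposition}\label{T1}
The operator $T_1$ is bounded on $L^p$ for $1<p<\infty$, uniformly in $a$ and $b$.
\end{proposition}

\begin{proof}
Let $x\in D_k$, $B=B(x,t_k)$ and $t\le t_k$. Then $s>t$ on $3B$. Write $\psi(t\sqrt H)=(1+t^2H)^{-n}R_t(1+t^2H)^{-n}$, where $R_t$ is uniformly bounded on $L^2$. By \eqref{interior} in each variable, its kernel satisfies
\[
|\nabla_z^i\nabla_{z'}^j\psi(t\sqrt H)(z,z')|\lesssim t^{-n-i-j},\qquad z,z'\in3B,\quad i,j\le2 .
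\]
It vanishes for $|z-z'|>t$. Integrating in $t$, we find that the kernel of $T_{a,\min(b,t_k)}$ is $O(|z-z'|^{-n})$ on $3B\times3B$, with first derivatives $O(|z-z'|^{-n-1})$.

This operator is bounded on $L^2$. Apply Calder\'on--Zygmund theory on the coordinate ball of radius $2t_k$ about $x$, which lies between $2B$ and $3B$. Together with finite propagation speed, this gives
\[
\|T_{a,\min(b,t_k)}f\|_{L^p(B)}\lesssim\|f\|_{L^p(2B)}.
\]
Cover each $D_k$ by such balls with $t_k$-separated centres. On their doubles $s$ is comparable to $2^k$, unless there is only one set $D_k$. So all the doubles together have bounded overlap, and we may sum.
\end{proof}

\subsection{Off-diagonal region}

\begin{proposition}\label{T2}
The operator $T_2$ is bounded on $L^p$ for $2\le p<p_+$, uniformly in $a$ and $b$.
\end{proposition}

\begin{proof}
Put $f_t=\theta(t\sqrt H)f$ and $G_t(x)=t^{-n/2}\|f_t\|_{L^2(B(x,3t))}$. The sublinear map $f\mapsto G$ is bounded from $L^2$ to $L^2(X\times\RR_+,dx\,dt/t)$, by the spectral theorem. It is bounded from $L^\infty$ to $L^\infty$, by finite propagation speed. Interpolation gives
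\begin{equation}\label{LP}
\int_0^\infty\|G_t\|_p^p\,\frac{dt}t\lesssim\|f\|_p^p .
\end{equation}
On $B(x,t)$, the function $\psi(t\sqrt H)f=\theta(t\sqrt H)f_t$ depends only on the values of $f_t$ in $B(x,2t)$. By Proposition~\ref{resolvent},
\begin{align*}
\|\one_{D_k}\nabla\psi(t\sqrt H)f\|_{L^p(B(x,t))}&\lesssim t^{n/p-n/2-1}(2^k/t)^\delta\|f_t\|_{L^2(B(x,2t))}\\
&\lesssim t^{-1}(2^k/t)^\delta\|G_t\|_{L^p(B(x,t))}.
\end{align*}
Sum over a maximal $t$-separated set of points $x$. Minkowski's and H\"older's inequalities then give
\[
\|T_2f\|_p^p\lesssim\sum_k\Big(\int_{t_k}^\infty(2^k/t)^\delta\|G_t\|_p\frac{dt}t\Big)^p
\lesssim\sum_k\int_{t_k}^\infty(2^k/t)^\delta\|G_t\|_p^p\frac{dt}t\lesssim\int_0^\infty\|G_t\|_p^p\frac{dt}t .
\]
We conclude by \eqref{LP}.
\end{proof}

\subsection{Exponents below $2$}

\begin{proposition}\label{low}
The operator $T$ is bounded on $L^p$ for $p_-<p<2$.
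\end{proposition}

\begin{proof}
By interpolation it suffices to prove weak type $(p,p)$. Let $q=p'$, so $2<q<q_+$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator on $X$.

The function $\Phi$ is even and of class $C^{2n}$, with rapidly decreasing derivatives. A dyadic decomposition of $\widehat\Phi$ gives $\Phi=\sum_{l\ge0}\Phi_l$, where $\Phi_l$ is even, $\operatorname{supp}\widehat\Phi_l\subset[-2^l,2^l]$, and $|\Phi_l(\lambda)|\lesssim2^{-nl}(1+|\lambda|)^{-M}$. For a ball $B$ of radius $r$, Proposition~\ref{resolvent} and finite propagation speed give
\begin{equation}\label{max}
\|\Phi(r\sqrt H)v\|_{L^q(B)}\lesssim\sum_l2^{-nl}r^{n/q-n/2}\|v\|_{L^2(2^{l+1}B)}\lesssim|B|^{1/q}\inf_B(\mathcal Mv^2)^{1/2}.
\end{equation}

Let $f\in L^2\cap L^p$ and $\alpha>0$. Take a Whitney covering of $O=\{\mathcal M|f|^p>\alpha^p\}$ by balls $B_i\subset O$ of radii $r_i$, with bounded overlap. Write $f=f_0+\sum b_i$, where $f_0=f\one_{X\setminus O}$ and the $b_i$ are restrictions of $f$ to disjoint subsets of the $B_i$. Then
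\[
|f_0|\le\alpha,\qquad\|b_i\|_p\lesssim\alpha|B_i|^{1/p},\qquad\sum|B_i|\lesssim|O|\lesssim\alpha^{-p}\|f\|_p^p .
\]
By \eqref{max} and Kolmogorov's inequality, for $v\in L^2$,
\[
\sum_i|\langle\Phi(r_i\sqrt H)b_i,v\rangle|\lesssim\alpha\int_O(\mathcal Mv^2)^{1/2}\lesssim\alpha|O|^{1/2}\|v\|_2 .
\]
So $f_1=f_0+\sum\Phi(r_i\sqrt H)b_i$ satisfies $\|f_1\|_2^2\lesssim\alpha^{2-p}\|f\|_p^p$. On the other hand, $T(1-\Phi(r_i\sqrt H))b_i=\lim_{a\to0}T_{a,r_i}b_i$ is supported in $3B_i$. Hence $Tf=Tf_1$ outside $\bigcup3B_i$. The $L^2$ bound now gives $|\{|Tf|>\alpha\}|\lesssim\alpha^{-p}\|f\|_p^p$.
\end{proof}

\subsection{Unboundedness}
In this subsection $\FF=\FF(X)$.

\begin{lemma}\label{limit}
Suppose that, on $X$,
\begin{equation}\label{hyp}
\|\nabla^m(1+t^2H)^{-M}f\|_p\le Ct^{n/p-n/2-m}\|f\|_2\qquad\text{for all }t>0 .
\end{equation}
Then for each $K\in\KK(X)$ and each $j$, $\nabla^mw_j$ is in $L^p$ near $0$.
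\end{lemma}

\begin{proof}
Let $X_i\to K$ be rescalings of $X$. They satisfy \eqref{hyp} with $t=1$. Given $f\in C_c^\infty(K^\circ)$, transplant it to functions $f_i$ on $X_i$ by the normal graphs. For $1\le l\le M$, the functions $(1+H_i)^{-l}f_i$ are bounded in $W^{1,2}$. Along a subsequence they converge smoothly on $K^\circ$ to functions $u_l\in W^{1,2}(K^\circ)$ with $(1+\Delta+V)u_l=u_{l-1}$ and $u_0=f$. By (H4), $u_M=(1+H)^{-M}f$ on $K$. Fatou's lemma and density now give \eqref{hyp} on $K$, with $t=1$, for all $f\in L^2$.

Let $\chi\in C_c^\infty([0,\infty))$ equal $1$ near $0$. Then $(\Delta+V)(\chi(\rho)w_j)=\chi_1(\rho)w_j$ with $\chi_1\in C_c^\infty(0,\infty)$. By iteration, $\chi(\rho)w_j$ lies in the domain of $H^M$. Hence $\nabla^m(\chi(\rho)w_j)\in L^p$.
\end{proof}

\begin{proposition}\label{sharp}
The operator $T$ is unbounded on $L^p(X)$ for $1<p\le p_-$. If $X$ is nondegenerate, it is also unbounded for $p_+\le p<\infty$.
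\end{proposition}

\begin{proof}
\emph{The upper endpoint.} Let $p_+<\infty$. Take a cone $K$ attaining $p_+$, and let $w$ be $w_1$ if $\FF$ is free and $w_0$ otherwise. Nondegeneracy gives $\nabla w\not\equiv0$. Since $\nabla w$ is locally in $L^2$, Lemma~\ref{spine}(ii) shows that $p_+>2$. It also shows that $\nabla w$ is not in $L^{p_+}$ near $0$. Moreover $p_+<q_+$: if $q_+<\infty$, then $\FF$ is not free, and we compare the two ratios in \eqref{exponents} on a cone attaining $q_+$.

Suppose that $T$ is bounded for some $p\ge p_+$. By interpolation it is bounded on $L^{p_+}$. Write
\[
\nabla(1+t^2H)^{-M}=T\,H^{1/2}(1+t^2H)^{-M}.
\]
Proposition~\ref{resolvent} with $m=0$ then gives \eqref{hyp} with $m=1$ and $p=p_+$. This contradicts Lemma~\ref{limit}.

\emph{The lower endpoint.} Let $q=q_+<\infty$, and take a cone $K$ attaining it. Then $\gamma_0<0$, and $w_0$ is not in $L^q$ near $0$. As $\nabla w_0$ is nonzero and locally in $L^2$, Lemma~\ref{spine}(ii) gives
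\[
\frac1{q_1}:=\frac1q+\frac1n\le\frac{1-\gamma_0}d<\frac12 .
\]
Thus $2<q_1<q$. Suppose that $T$ is bounded for some $p\le p_-$. Then it is bounded on $L^{p_-}$.

Let $f\in L^2\cap L^{p_-}$. By \eqref{sob}, the functions $\int_a^b\psi(t\sqrt H)f\,dt$ converge in $L^{2n/(n-2)}$ to a function $v$ with $\nabla v=Tf$. By (H4) and a cutoff, (H2) holds for functions in $W^{1,2}$ that vanish off a set of finite measure. Apply it to the usual power of $\min((|v|-\varepsilon)_+,1/\varepsilon)$ and let $\varepsilon\to0$. Since $1/q_1'=1/p_--1/n$, we obtain
\[
\|v\|_{q_1'}\lesssim\|\nabla v\|_{p_-}\lesssim\|f\|_{p_-}.
\]
Since $q_1'<2$, it follows that $v\in W^{1,2}$, and then $H^{1/2}v=f$. The dual of Proposition~\ref{resolvent}, with $m=0$ and exponent $q_1$, gives
\[
\|(1+t^2H)^{-M}f\|_2=\|H^{1/2}(1+t^2H)^{-M}v\|_2\lesssim t^{n/q_1-n/2-1}\|v\|_{q_1'}\lesssim t^{n/q-n/2}\|f\|_{p_-}.
\]
By duality, \eqref{hyp} holds with $m=0$ and exponent $q$. This contradicts Lemma~\ref{limit}.
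\end{proof}

\subsection{Proofs of main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\FF=\FF(X)$. By Lemma~\ref{attained}, $I(X)=(p_-,p_+)$. Boundedness follows from Propositions~\ref{T1}, \ref{T2} and~\ref{low}. The converse is Proposition~\ref{sharp}.
\end{proof}

For Theorem~\ref{minimal} we need the Choi--Wang inequality on links that may be singular.

\begin{proposition}\label{CW}
Let $C\subset\RR^{d+1}$ be a singular area-minimizing cone, and let $\Sigma=C^\circ\cap S^d$. Every nonconstant eigenfunction $\phi\in W^{1,2}(\Sigma)$ of $\Delta_\Sigma$ has eigenvalue $\lambda\ge(d-1)/2$. In particular, $\Sigma$ is connected.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{solutions} to the area-minimizing hypersurfaces in $\RR^{d+1}$, with $V=0$, $u=1$, $m=0$ and $\kappa=7$. As $s$ is homogeneous on $C$, the area of $\Sigma\cap\{s\le\varepsilon\}$ is $O(\varepsilon^{7/2})$. (Sharper bounds are in \cite{CN,NV}.) Extend $s$ to a $1$-Lipschitz function on $S^d$ by
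\[
s(z)=\min_{x\in\overline\Sigma}\big(|z-x|+s(x)\big).
\]
By (H1), an $\varepsilon$-separated subset of $\overline\Sigma\cap\{s\le\varepsilon\}$ has $O(\varepsilon^{7/2-(d-1)})$ points. So the volume of $\{s\le\varepsilon\}$ in $S^d$ is $O(\varepsilon^{9/2})$.

The Sobolev inequality on $\Sigma$ and Moser iteration show that $\phi$ is bounded. Extend it by zero to $\overline\Sigma$, and let $v$ be the Perron solution of the Dirichlet problem on $S^d\setminus\overline\Sigma$ with these data. Then $v$ is bounded, equals $\phi$ on $\Sigma$, and is smooth up to $\Sigma$ from each side. In a regular ball, $C$ is a $1$-Lipschitz minimal graph, so it has scale-invariant interior derivative bounds of all orders, and so does $\phi$. Interior and boundary Schauder estimates give $|\nabla^jv|\lesssim s^{-j}$ for $j=1,2$. In particular $\nabla v\in L^2(S^d)$.

Let $U=\frac12\nabla|\nabla v|^2$. Bochner's formula gives $\operatorname{div}U\ge(d-1)|\nabla v|^2$ off $\overline\Sigma$. On a side of $\Sigma$ with outward normal $\nu$, minimality gives $\nabla^2v(\nu,\nu)=\lambda\phi$. Therefore
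\[
\langle U,\nu\rangle=\lambda\phi\,\partial_\nu v+\langle\nabla\phi,\nabla\partial_\nu v\rangle-\langle\nabla_{\nabla\phi}\nu,\nabla\phi\rangle .
\]
The last term cancels when the two sides are added. Let $b$ be the sum of the two outward normal derivatives of $v$, and let $\eta=\min(1,(s/\varepsilon-1)_+)$. Integrating by parts on $S^d\setminus\overline\Sigma$ and then on $\Sigma$ gives
\[
\int\eta\operatorname{div}U=2\lambda\int_\Sigma\eta\phi b+O(\varepsilon^{1/2}),\qquad
\int\eta|\nabla v|^2=\int_\Sigma\eta\phi b+O(\varepsilon^{1/2}).
\]
Indeed, the terms containing $\nabla\eta$ are supported in $\{\varepsilon\le s\le2\varepsilon\}$, with integrands $O(\varepsilon^{-4})$ on $S^d$ and $O(\varepsilon^{-3})$ on $\Sigma$. Letting $\varepsilon\to0$, we get $(d-1)\int|\nabla v|^2\le2\lambda\int|\nabla v|^2$.

Finally, $\nabla v\not\equiv0$. Otherwise $v$ would be constant on the complement of $\overline\Sigma\setminus\Sigma$ in $S^d$, which is connected, and so $\phi$ would be constant.
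\end{proof}

\begin{proof}[Proof of Theorem~\ref{minimal}]
By Section~\ref{sec:examples}, a translate of $X$ belongs to a conical family. By Lemma~\ref{spine}, a singular cone $K$ in this family is $\RR^{n-d}\times C$ with $d=d(K)$. The factor $C$ is a singular area-minimizing cone, so $d\ge7$. By \eqref{product}, $I(K)$ may be computed on $C$.

The set $K^\circ$ is connected by Proposition~\ref{CW}. If $A$ vanished on it, then $K$ would be a hyperplane. So $X$ is nondegenerate for each $c$ considered, and Theorem~\ref{main} gives (i) and (ii).

For (iii), use the family of all area-minimizing hypersurfaces through $0$, with $V=0$. Here $p_-=1$. Proposition~\ref{CW} shows that $\gamma_1=\gamma_1(C)$ satisfies
\[
\gamma_1(\gamma_1+d-2)\ge\frac{d-1}2 .
\]
Hence $\gamma_1>1/2$, and the upper endpoint of $I(K)$ exceeds $16$ if $d\ge8$. If $d=7$, then $\gamma_1\ge(\sqrt{37}-5)/2$, and the endpoint is at least $14/(7-\sqrt{37})=\frac76(7+\sqrt{37})$. The constants in Propositions~\ref{T1}--\ref{low} depend only on $p$ and on the family, and this family depends only on $n$.
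\end{proof}

\begin{proof}[Proof of Corollary~\ref{yau}]
Every singular area-minimizing cone $K$ belongs to $\KK(K)$. So by Theorem~\ref{minimal}, statement (i) holds exactly when $\gamma_1(K)\ge1$ for all such $K\subset\RR^{n+1}$. The coordinate functions are harmonic on $K$, so $\gamma_1(K)\le1$ always. The link is connected, and its first positive eigenvalue is $\gamma_1(\gamma_1+n-2)$. This equals $n-1$ exactly when $\gamma_1=1$. For a hyperplane, (ii) holds trivially.
\end{proof}

\end{document}
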